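\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Leg}{\mathit{Leg}}
\newcommand{\Sh}{\mathit{Sh}}
\newcommand{\Loc}{\mathit{Loc}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
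\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[Fillings of augmented Legendrians]{Fillings of augmented Legendrians, algebraic $K$-theory, and scissors congruence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to cobordism the Legendrian submanifolds of $\R^{2n+1}$ equipped with an augmentation, in the form of a simple sheaf. In every dimension, the cobordism groups fit into an exact sequence with the classical Legendrian cobordism groups and the algebraic $K$-groups of the coefficient ring. This decides which augmentations are induced by immersed exact Lagrangian fillings. Over $\Z$ or $\F_2$ all of them are, provided $n\leq 3$. For surfaces over an algebraically closed field the cobordism group is the scissors congruence group: it is generated by cone point tori, subject only to the five term relation.
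\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

An exact Lagrangian filling of a Legendrian submanifold induces an augmentation of its Legendrian contact homology dg-algebra \cite{EHK}, but many augmentations do not arise from embedded fillings. For knots in $\R^3$, Pan and Rutherford \cite{PR} closed this gap. They showed that every augmentation to $\F_2$ is induced by an {\it immersed} filling carrying an augmentation of its own. For surfaces, Rutherford and Sullivan \cite{RS} have recently found skein relations that compare the numbers of augmentations before and after a surgery. In this article we ask which augmentations are induced by fillings, and more generally when two augmented Legendrians are cobordant. We answer both questions in all dimensions, using the sheaf model for augmentations.

To state the results, fix a commutative ring $R\neq 0$. An {\bf augmented Legendrian} is a closed Legendrian $\Lambda\subset J^1\R^n$ together with a compactly supported complex of sheaves of $R$-modules on $\R^n\times\R$ that is microsupported on $\Lambda$ with microlocal rank one. Such sheaves are called {\it simple}. A {\bf cobordism} is a Legendrian with a simple sheaf over $\R^n\times[0,1]$, and a {\bf filling} is a cobordism to the empty set. The Lagrangian projection of a filling is an immersed exact Lagrangian filling, as in \cite{PR}. We write $\Omega_n(R)$ for the cobordism group.

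A simple sheaf induces on $\Lambda$ a {\it brane}, that is, a Maslov potential and a twisted rank one local system. Let $\Leg_n(R)$ be the cobordism group of Legendrians with branes. This is a version of Arnold's group \cite{Ar}, and the $h$-principle reduces it to algebraic topology \cite{El}. See Section \ref{sec:sheaves} for the detailed definitions.

\begin{theorem}\label{thm:main}
There is an infinite loop space $M(R)$ with $\pi_nM(R)=\Leg_n(R)$, and an infinite loop map $\chi:M(R)\to K(R)=\Z\times BGL(R)^+$, with the following properties.
\begin{enumerate}
\item There is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to \Leg_{n+1}(R)\stackrel{\chi}{\to}K_{n+1}(R)\stackrel{\partial}{\to}\Omega_n(R)\to \Leg_n(R)\stackrel{\chi}{\to}K_n(R)\to\cdots
\end{equation}
in which the unlabeled map replaces a sheaf by its brane.
\item Let $V$ be a local system of finite complexes of free $R$-modules on a closed manifold $B$. Then $V$ is the restriction to $z\gg0$ of a simple sheaf on $B\times\R$, vanishing for $z\ll0$ and microsupported on a closed Legendrian in $J^1B$, if and only if its classifying map $B\to K(R)$ lifts up to homotopy to $M(R)$.
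\end{enumerate}
\end{theorem}

By (1), an augmented Legendrian whose brane bounds has exactly one further obstruction to being fillable. This obstruction lies in $K_{n+1}(R)/\chi(\Leg_{n+1}(R))$, and all of its values occur. Part (2) determines which local systems on the zero section of $T^*B$ are represented by closed immersed exact Lagrangians with rank one data.

The closest earlier result is the theorem of Igusa and Klein \cite[Chapter 3]{Ig}. It identifies a simplicial space of acyclic based filtered complexes with the homotopy fiber of $Q(BG_+)\to K(R)$, for $G\subset R^\times$. Theorem \ref{thm:main} is a contact geometric counterpart, in which fronts have arbitrary singularities and Legendrian cobordism replaces stable homotopy. The idea that $K$-theory should give Legendrian invariants goes back to Eliashberg and Gromov \cite{EG}, and was developed by \'Alvarez-Gavela and Igusa \cite{AI}. The map $\chi$ is in the spirit of Beilinson's microlocal index \cite{Be}, and (2) is modeled on the converse Riemann--Roch theorem of Dwyer, Weiss and Williams \cite{DWW}.

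\begin{remark}
For the correspondence between simple sheaves and augmentations of the dg-algebra, see \cite{NRSSZ} for knots, \cite{RS2} for surfaces, and \cite{GPS} in general. All our statements and proofs concern sheaves. We do not prove that our notion of filling agrees with the one defined by holomorphic disks.
\end{remark}

\subsection{Computations with the exact sequence}
Whether the statement of Pan and Rutherford persists in higher dimensions depends on the coefficients.

\begin{theorem}\label{thm:low}
\begin{enumerate}
\item For $R=\Z$ or $\F_2$ and $n\leq3$, every augmented Legendrian has a filling. Moreover, $\chi:\Leg_3(\Z)\to K_3(\Z)\cong\Z/48$ is an isomorphism.
\item For $R=\F_q$ and $n$ odd, an augmented Legendrian has a filling if and only if its brane bounds.
\item After in\-ver\-ting $6$, the group $\Omega_2(\F_q)$ is isomorphic to $\Z/(q+1)$. In particular, some augmented surface over $\F_4$ has no filling.
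\end{enumerate}
\end{theorem}

For surfaces over an algebraically closed field we obtain generators and relations. Recall that a trivalent graph $G\subset S^2$ determines a Legendrian $2$-weave $\Lambda_G\subset\R^5$. A proper coloring of the faces of $G$ by points of $\mathbb{P}^1(\F)$ determines a simple sheaf on it \cite{TZ}. For the tetrahedral graph, $\Lambda_G$ is the cone point torus $T_{\mathit{cone}}$; see \cite[Section 9]{RS}. Let $T(\ell_0,\ell_1,\ell_2,\ell_3)\in\Omega_2(\F)$ denote its class with the indicated colors.

The {\bf scissors congruence group} $\cP(\F)$, also called the pre-Bloch group, is generated by the $PGL_2(\F)$-orbits $[\ell_0,\ell_1,\ell_2,\ell_3]$ of distinct points in $\mathbb{P}^1(\F)$. Its relations are the five term relations
\begin{equation}\label{eq:five}
\sum_{i=0}^4(-1)^i[\ell_0,\ldots,\widehat{\ell_i},\ldots,\ell_4]=0.
\end{equation}
For $\F=\C$, the generators are the ideal hyperbolic tetrahedra.

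\begin{theorem}\label{thm:scissors}
Let $\F$ be algebraically closed. Then
\[
t:\cP(\F)\to\Omega_2(\F),\qquad [\ell_0,\ell_1,\ell_2,\ell_3]\mapsto T(\ell_0,\ell_1,\ell_2,\ell_3)
\]
is an isomorphism. The class of a colored $2$-weave with connected graph $G$ corresponds to the class of the ideal polyhedron dual to $G$,
\begin{equation}\label{eq:polyhedron}
\sum_{v}\,[\ell,\ell_1(v),\ell_2(v),\ell_3(v)].
\end{equation}
Here $v$ runs over the vertices of $G$, the $\ell_i(v)$ are the colors around $v$ in cyclic order, and $\ell$ is any unused color.
\end{theorem}

Thus every augmented surface over $\C$ has a hyperbolic volume and a Dehn invariant. The Dehn invariant turns out to be the class of the brane. A dictionary between tetrahedra and singular spectral covers appears in \cite{DGG, TZ, FN}. The new assertions are that tetrahedra generate the whole cobordism group, and that there are no further relations.

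\begin{corollary}\label{cor:3mfd}
Let $V$ be a local system of finite dimensional vector spaces over an algebraically closed field, on a closed connected oriented $3$-manifold $B$. Then $V$ is represented by a simple sheaf, as in Theorem \ref{thm:main} (2), if and only if its Bloch invariant vanishes. In particular, no lift to $SL_2(\C)$ of the holonomy of a hyperbolic metric is so represented.
\end{corollary}

\subsection{Further questions}
The skein relation (SR2) of \cite{RS} involves two weaves that differ by the flip of an edge. When the four adjacent colors are distinct, (\ref{eq:polyhedron}) shows that their classes differ by one tetrahedron.

\begin{question}
Weight each augmentation by a character of $\Omega_2(\F_q)$, evaluated on its cobordism class. What skein relations do the resulting counts satisfy?
\end{question}

\begin{question}
Does Theorem \ref{thm:main} (2) extend from cotangent bundles to Weinstein manifolds?
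\end{question}

\subsection{Methods and organization}
We regard a sheaf on $B\times\R$ as a family of filtered complexes, and cut it at heights that miss the front. The complexes found at the cuts form a point of Waldhausen's $S_\bullet$-construction \cite{Wa}. The main observation is that the ways of filling in the layers between the cuts form a torsor over a product of spaces of augmented Legendrians. In a thin enough layer, on the other hand, a sheaf carries no more information than its brane. The technique of cutting and rescaling is borrowed from the theory of cobordism categories \cite{GMTW, GRW}.

Section \ref{sec:sheaves} collects the facts about sheaves that we use. Section \ref{sec:spaces} constructs classifying spaces and proves the torsor property. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Theorem \ref{thm:low} in Section \ref{sec:examples}. Section \ref{sec:weaves} contains the proofs of Theorem \ref{thm:scissors} and Corollary \ref{cor:3mfd}.

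\section{Sheaves and branes}\label{sec:sheaves}

Categories of complexes are regarded as stable $\infty$-categories. We write $\cC$ for the category of finite complexes of finitely generated free $R$-modules, and $\cC^\simeq$ for its space of objects.

\subsection{Simple sheaves}
For a manifold $Y$, identify $J^1Y$ with the part of the cosphere bundle of $Y\times\R$ where the $dz$-component is negative. A sheaf microsupported in $J^1Y$ then has continuation maps from lower to higher values of $z$.

\medskip
\noindent{\bf Standing assumption.} Legendrians are embedded, their front projections $\Lambda\to Y\times\R$ are proper, and their base projections $\Lambda\to Y$ have discrete fibers.
\medskip

The last condition is generic, also in families, so by (1) below it has no effect on cobordism groups. It implies that a front meets each vertical line in a closed discrete set.

Let $\cQ$ be the sheaf of categories on $Y\times\R$ associated to $O\mapsto\Sh(O)/\Loc(O)$, the quotient by the locally constant complexes. A sheaf, an object of such a quotient, or a section of $\cQ$ is {\bf simple} if its microsupport at infinity is a Legendrian $\Lambda\subset J^1Y$, possibly empty, and its microstalks are shifts of $R$. A {\bf brane} on $\Lambda$ is a simple section of $\cQ$ with microsupport $\Lambda$. We use the following known facts.

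\begin{proposition}\label{prop:facts}
\begin{enumerate}
\item A compactly supported contact isotopy of $J^1Y$ carries simple sheaves and branes along, and produces a simple sheaf or brane on its trace \cite{GKS}.
\item Suppose $f:Y'\to Y$ is transverse to $\Lambda\to Y$, and the induced Legendrian immersion in $J^1Y'$ is an embedding. Then pullback by $f$ preserves simplicity \cite[Sections 5.4 and 7.5]{KS}.
\item Sections of $\cQ$ microsupported in $\Lambda$ are the same as microlocal sheaves on $\Lambda$. A brane determines a Maslov potential and a principal $R^\times/\{\pm1\}$-bundle on $\Lambda$. For $Y=\R^n$, the branes with a given Maslov potential correspond to {\bf twisted local systems}. These are the free rank one local systems on the stable oriented frame bundle of $\Lambda$ that have holonomy $-1$ around the fiber \cite[Parts III and X]{Gu}.
\end{enumerate}
\end{proposition}

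\subsection{Cobordism}
\begin{definition}
We associate the following spaces ($\infty$-groupoids) to $Y$. In each case fronts are required to lie in $Y\times(0,1)$.
\begin{itemize}
\item $\cM(Y)$ consists of the Legendrians with branes.
\item $\cL(Y)$ consists of the simple sheaves $F$ that vanish for $z\leq0$. The restriction of $F$ to any level $z\geq1$ is a local system $F_\infty$ on $Y$ with stalks in $\cC$.
\item For $V\in\cC$, the space $\cL_V(Y)$ consists of the $F\in\cL(Y)$ with an identification of $F_\infty$ with the constant local system $V$. We put $\cW=\cL_0$.
\end{itemize}
For any of these theories $\cX$, a {\bf cobordism} is an object of $\cX(Y\times\R)$ that is pulled back from $Y$ near each end. When $Y=\R^n$, we require all supports to lie over a compact subset of $\R^n$. The sets of cobordism classes for $\cW$ and $\cM$ are then $\Omega_n(R)$ and $\Leg_n(R)$.
\end{definition}

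Rescaling $z$ allows us to replace $(0,1)$ by any bounded interval, and we do so freely. Note that $\cL_V(\mathit{pt})$ is never empty. [Filter $V$ by adding one basis element at a time.]

\section{Classifying spaces}\label{sec:spaces}

\subsection{Realization}
For a presheaf of spaces $\cY$ on smooth manifolds, let $|\cY|$ be the geometric realization of $p\mapsto\cY(\Delta^p_e)$. Here $\Delta_e^p$ is the affine span of the standard simplex. We use the following properties; see \cite{ADH, BBP}.
\begin{enumerate}
\item[(R1)] Realization preserves colimits and finite products. It inverts maps that are equivalences on stalks, and it sends the constant sheaf with value $S$ to $S$.
\item[(R2)] A {\bf natural concordance}, that is, a natural map $\cY(B)\to\cY'(B\times\R)$, gives a homotopy between the maps induced by its restrictions to $0$ and $1$.
\item[(R3)] If $\cY$ is a sheaf, then $[B,|\cY|]$ is the set of concordance classes of sections over $B$. The group $\pi_n|\cY|$ consists of the concordance classes of sections over $\R^n$ that are identified with the base point outside a compact set.
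\end{enumerate}
By (R1), realization commutes with taking the fibers of a map to a constant sheaf $S$. [The source is the colimit over $S$ of the fibers.]

Legendrians can only be pulled back along transverse maps. To obtain sheaves on the category of manifolds, we add auxiliary variables.

\begin{construction}\label{con:unfold}
Let $\cX^N(B)$ be the space of germs along $B\times\{0\}$ of objects of $\cX$ over $B\times\R^N$, subject to one condition: each slice $\{b\}\times\R^N$ is transverse to the Legendrian and cuts out an embedded Legendrian. We call these objects {\bf unfoldings}. By Proposition \ref{prop:facts} (2), they can be pulled back along every smooth map $B'\to B$, and they form a sheaf. Pullback by the projection $\R^{N+1}\to\R^N$ gives maps $\cX^N\to\cX^{N+1}$. We put $|\cX|=\operatorname{colim}_N|\cX^N|$.
\end{construction}

\begin{proposition}\label{prop:PT}
For a closed manifold $B$, the set $[B,|\cX|]$ is the set of cobordism classes in $\cX(B)$. Moreover, $\pi_n|\cW|=\Omega_n(R)$ and $\pi_n|\cM|=\Leg_n(R)$.
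\end{proposition}

\begin{proof}
By (R3), we must compare concordance classes of unfoldings with cobordism classes. Embed $B$ in $\R^k$, and let $r$ be the retraction of a tubular neighborhood. Pullback along $(b,w)\mapsto r(b+w)$ turns an object of $\cX(B)$ into an unfolding, since this map is a submersion on each slice.

Conversely, consider an unfolding with Legendrian $\Lambda$. Distinct points of $\Lambda$ can be moved independently by contact isotopies. By transversality, a small generic isotopy therefore makes $B\times\{0\}$ transverse to $\Lambda$, with embedded induced Legendrian. The condition on slices is open, so this isotopy gives a concordance of unfoldings. We then restrict to $B\times\{0\}$. Applying both constructions over $B\times\R$, relative to the ends, shows that they are well defined on classes.

Unfolding and then restricting is the identity. For the other composition, start with an unfolding in $\cX^N(B)$ that is in general position as above. Choose a smooth $\rho:\R\to[0,1]$ with $\rho(0)=0$ and $\rho(1)=1$, and pull back along
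\[
(b,s,v,w)\mapsto\big(r(b+\rho(s)w),\,(1-\rho(s))v\big),\qquad (v,w)\in\R^N\times\R^k.
\]
A slice maps submersively to $\{b\}\times\R^N$ if $\rho=0$, to $B\times\R^N$ if $0<\rho<1$, and to $B\times\{0\}$ if $\rho=1$. In each case the condition of Construction \ref{con:unfold} holds, so this is the required concordance. For $B=\R^n$, the same argument with $r=\mathit{id}$ preserves compact supports.
\end{proof}

The same general position argument applies over a compact manifold, relative to its boundary.

\subsection{Direct sums}\label{sec:sums}
For $\cX=\cM$, $\cL$ or $\cW$, let $\cX^N\langle m\rangle\subset(\cX^N)^m$ consist of the tuples whose Legendrians are disjoint in each slice. Direct sum makes $m\mapsto\cX^N\langle m\rangle$ a $\Gamma$-object in the sense of Segal \cite{Se}.

Let $u$ be a new auxiliary variable, and {\bf tilt} the $j$-th member of a tuple by the shear $z\mapsto z+sju$. For $s\neq0$ the members become disjoint, since they have different slopes in the $u$-direction. Taking $s=1$ gives a map $(\cX^N)^m\to\cX^{N+1}\langle m\rangle$. Varying $s$ shows that both of its composites with the inclusion are naturally concordant to stabilization. Thus $|\cX\langle m\rangle|\simeq|\cX|^m$, and $|\cX|$ is an $E_\infty$-space.

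The monoid $\pi_0|\cM|$ is the group $\Z$. [Sheets with adjacent Maslov potentials cancel at a cusp, and the signed number of sheets is invariant.] We define $M(R)=|\cM|$.

\begin{lemma}\label{lem:torsor}
The $E_\infty$-space $|\cW|$ is grouplike. For every $V\in\cC$ and $E\in\cL_V(\mathit{pt})$, direct sum with $E$ is an equivalence $|\cW|\to|\cL_V|$.
\end{lemma}

\begin{proof}
If some level lies above the front of $F$ and below the front of $F'$, then
\begin{equation}\label{eq:hom}
\mathit{Hom}(F',F)\simeq\mathit{Hom}(F'_\infty,F_\infty).
\end{equation}
Indeed, $F$ agrees near the support of $F'$ with the sheaf that equals $F_\infty$ at all heights. Let $E^+$ be a translate of $E$ lying above all other fronts under consideration. For $F\in\cL_V$, put
\[
c(F)=\cone(E^+\to F)\in\cW,
\]
where the map corresponds to $\mathit{id}_V$. We show that $c$ is a homotopy inverse to $E\oplus-$.

\medskip
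\noindent{\bf Step 1.} {\it $c(E)$ is null-cobordant.} Let $\tau_a$ denote upward translation by $a$. Consider the family given by $\cone(\tau_{s^{3/2}}E\to\tau_{-s^{3/2}}E)$ for $s\geq0$, and by zero for $s<0$. It is simple along a union of parallel cusps, which is an embedded Legendrian. It has $c(E)$ as a slice, up to translation.

When $V=0$ we have $c(E)=E\oplus E^+[1]$. Hence $\pi_0|\cW|$ is a group.

\medskip
\noindent{\bf Step 2.} For $H\in\cW$ we have $c(E\oplus H)=c(E)\oplus H$. By Step 1, this composition is homotopic to the identity.

\medskip
\noindent{\bf Step 3.} For $F\in\cL_V$ and $a,b\in\{0,1\}$, let $C_{a,b}$ be the cone of the map $E^+\to E\oplus F$ that corresponds to $(a,b):V\to V\oplus V$. Thus
\[
C_{0,1}=E\oplus c(F),\qquad C_{1,0}=c(E)\oplus F.
\]
Suppose $E$ is placed below $F$. Then (\ref{eq:hom}) gives a map $F\to E$, and the resulting unipotent automorphism of $E\oplus F$ identifies $C_{0,1}$ with $C_{1,1}$. If instead $E$ is placed above $F$, the map $E\to F$ identifies $C_{1,0}$ with $C_{1,1}$.

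Now tilt $E$ and slide it from the first position to the second, keeping it below $E^+$. The cones $C_{1,1}$ form a natural concordance from $E\oplus c(F)$ to $c(E)\oplus F$. Step 1 completes the proof.
\end{proof}

\section{Proof of the exact sequence}\label{sec:proof}

\subsection{Cutting a front into layers}
Let $\Psi(Y)$ be the space of simple objects of $\Sh(Y\times\R)/\Loc(Y\times\R)$, and let $\Phi(Y)$ be the space of branes. In both cases we place {\it no bound on the height of the front}. We apply Construction \ref{con:unfold} to $\Psi$ and $\Phi$, and suppress $N$ from the notation.

A {\bf cut} of an unfolding over $B$ is a smooth function $B\to\R$ whose graph misses the front over $B\times\{0\}$. Let $\Psi_q(B)$ be the space of unfoldings together with cuts $t_0\leq\cdots\leq t_q$. Omitting and repeating cuts makes $\Psi_\bullet$ a simplicial presheaf. Let $\Psi'_q\subset\Psi_q$ be defined by the condition $t_i=i$. Define $\Phi_q$ and $\Phi'_q$ in the same way. We write $\|\cdot\|$ for realization in all variables, including $q$.

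\begin{lemma}\label{lem:cuts}
The following maps are equivalences after realization, and so are their analogues for $\Phi$:
\begin{enumerate}
\item the map $\Psi_\bullet\to\Psi$ that forgets the cuts;
\item the inclusion $\Psi_q'\to\Psi_q$;
\item the restriction of $\Psi'_q$ to germs along $\{0\leq z\leq q\}$, and the restriction of $\Psi$ to germs along $\{z=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On stalks, the fiber over an unfolding is the nerve of its poset of germs of cuts. This poset is filtered, because the front meets a vertical line in a closed discrete set, so there are arbitrarily large constant cuts. Its nerve is therefore contractible, and (R1) applies.

(2) For $s\in[0,1]$, put $t_i^s=(1-s)t_i+si$. Let $\phi_s:\R\to\R$ be the monotone map that sends each $t_i^s$ to $t_i$, is affine in between, and is a translation on the two outer rays. It depends continuously on $(b,s)$. Near the preimage of the front it is a smooth family of local diffeomorphisms, and away from the front the sheaf is locally constant. Pullback by $\phi_s$ is therefore a natural concordance. It starts at the identity, ends in $\Psi'_q$, and is constant on $\Psi'_q$.

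(3) Let $I$ be $[0,q]$ or $\{0\}$, and let $I'\supset I$ be an open interval. The inclusion $I'\to\R$ is isotopic to a diffeomorphism through embeddings that fix $I$. Hence restriction to $\{z\in I'\}$ is naturally concordant to an isomorphism. Now pass to the filtered colimit over $I'$.
\end{proof}

Direct sums are defined on $\Psi_q$ and $\Phi_q$ as in Section \ref{sec:sums}, using tuples that share their cuts. By (2) and tilting, $|\Psi_\bullet|$ and $|\Phi_\bullet|$ are simplicial $E_\infty$-spaces.

\begin{proposition}\label{prop:BM}
Passing to branes gives an equivalence $\|\Psi_\bullet\|\simeq\|\Phi_\bullet\|$. Moreover, the natural map $|\cM|\simeq|\Phi_1|\to\Omega\|\Phi_\bullet\|$ is an equivalence.
\end{proposition}

\begin{proof}
The germs of $\Psi$ and of $\Phi$ along $\{z=0\}$ have the same stalks, by the definition of $\cQ$. The first claim thus follows from (1) and (3) of Lemma \ref{lem:cuts}.

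A brane whose front misses the levels $0,\ldots,q$ is, over $[0,q]$, a list of $q$ independent branes. By (2) and (3), the Segal maps $|\Phi_q|\to|\cM|^q$ are therefore equivalences. Since $|\cM|$ is grouplike, the second claim follows from \cite[Proposition 1.5]{Se}.
\end{proof}

\subsection{The map to the $S_\bullet$-construction}
Let $S_q$ be the space of diagrams $V_0\to\cdots\to V_q$ in $\cC$, modulo constant diagrams. Each class has a unique representative with $V_0=0$. The simplicial space $S_\bullet$ is Waldhausen's construction \cite{Wa}. We have $S_1=\cC^\simeq$ and $\Omega\|S_\bullet\|=K(R)$. Restricting a sheaf to its cuts gives a map of simplicial $E_\infty$-spaces
\[
p_\bullet:|\Psi_\bullet|\to S_\bullet.
\]

\begin{proposition}\label{prop:fiber}
The fiber of $p_q$ over $V_0\to\cdots\to V_q$ is $\prod_{i=1}^q|\cL_{V_i/V_{i-1}}|$, compatibly with direct sums. Moreover, $|\Psi_0|$ is contractible, and $p_1$ is the map $|\cL|\to\cC^\simeq$ given by $F\mapsto F_\infty$.
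\end{proposition}

\begin{proof}
By Lemma \ref{lem:cuts}, we may work with germs along $[0,q]$ whose fronts miss the integer levels. The restriction $F_0$ of such a sheaf $F$ to the level $0$ is locally constant, and continuation gives a map $F_0\to F$. Taking its cone identifies sheaves modulo local systems with sheaves that vanish at the level $0$. This proves the statements for $q=0$ and $q=1$.

In general, fix the diagram $V_\bullet$. Then $F$ amounts to independent sheaves $F^i$ on the layers $[i-1,i]$, where the continuation map of $F^i$ across its layer is identified with $V_{i-1}\to V_i$. The assignment $F^i\mapsto F^i/V_{i-1}$ is an equivalence from the space of these sheaves to $\cL_{V_i/V_{i-1}}$. Its inverse is pullback along $V_i\to V_i/V_{i-1}$. The claim now follows from (R1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G_q$ be the fiber of $p_q$ over the zero diagram. Then $G_q\simeq|\cW|^q$ is a grouplike $E_\infty$-space, and it acts on $|\Psi_q|$ over $S_q$. By Proposition \ref{prop:fiber} and Lemma \ref{lem:torsor}, every fiber of $p_q$ is a $G_q$-torsor. Thus $S_q$ is the homotopy quotient of $|\Psi_q|$ by $G_q$, naturally in $q$.

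Geometric realization commutes with finite products and colimits, and hence with homotopy quotients. We obtain a principal fibration
\[
\|G_\bullet\|\to\|\Psi_\bullet\|\to\|S_\bullet\|.
\]
We have $\Omega\|G_\bullet\|\simeq|\cW|$ by \cite[Proposition 1.5]{Se}, and $\Omega\|\Psi_\bullet\|\simeq M(R)$ by Proposition \ref{prop:BM}. Looping therefore gives a fiber sequence of infinite loop spaces
\[
|\cW|\to M(R)\stackrel{\chi}{\to}K(R).
\]
Its first map passes from a sheaf to its brane. With Proposition \ref{prop:PT}, this proves (1).

The maps from $1$-simplices to loops give a square of $E_\infty$-spaces
\begin{equation}\label{eq:square}
\begin{CD}
|\cL| @>>> M(R)\\
@VVV @VV{\chi}V\\
\cC^\simeq @>>> K(R).
\end{CD}
\end{equation}
It is a map of principal $|\cW|$-fibrations, so it is homotopy cartesian. The classifying map $B\to\cC^\simeq$ of $V$ thus lifts to $|\cL|$ if and only if its composite to $K(R)$ lifts to $M(R)$. By Proposition \ref{prop:PT}, a lift to $|\cL|$ exists if and only if some $F\in\cL(B)$ has $F_\infty\cong V$. This proves (2).
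\end{proof}

\section{First examples}\label{sec:examples}

A rank one local system is represented by a single horizontal sheet. This gives a map $BR^\times\to|\cL|\to M(R)$, which extends to an infinite loop map
\[
j:Q(BR^\times_+)\to M(R).
\]
By (\ref{eq:square}), $\chi\circ j$ is the standard map defined by monomial matrices.

Next, let $B$ be a closed oriented $n$-manifold. A Legendrian with a brane over $B$ is oriented by its Maslov potential, so it has a fundamental class in $H_n(R^\times/\{\pm1\})$. This class is a bordism invariant of the corresponding map $B\to M(R)$. In particular, we obtain a homomorphism
\[
h:\Leg_n(R)\to H_n(R^\times/\{\pm1\}).
\]

\begin{proposition}\label{prop:classical}
Let $\F$ denote a field.
\begin{enumerate}
\item The map $\chi$ identifies $\Leg_1(R)$ with $R^\times\subset K_1(R)$.
\item We have $\Leg_2(\Z)=\Z/2$, $\Leg_3(\Z)=\Z/48$, $\Leg_2(\F_2)=0$, and $\Leg_3(\F_2)=\Z/3$.
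\item For $R=\F$ and $n=2,3$, the map $h$ is an isomorphism after inverting $6$. Rationally, $h\circ j_*$ is the stable Hurewicz isomorphism.
\item If $\F$ is algebraically closed, then $h$ identifies $\Leg_2(\F)$ with $\bigwedge^2\F^\times$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the $h$-principle for Legendrian immersions, general position, and Proposition \ref{prop:facts} (3). They show that $\Leg_n(R)$ is the bordism group of oriented $n$-manifolds $\Lambda$ with a twisted local system and a stable $SU$-trivialization of $T\Lambda\otimes\C$. [The Maslov potential supplies the orientation and the reduction from $U$ to $SU$.]

The group $SU$ is $2$-connected, so the trivialization can be ignored for $n\leq2$. For $n=3$ it always exists. The obstruction to extending it over a connected bounding $4$-manifold is the relative class $c_2\in\Z$, and all values occur. For a closed $4$-manifold, this number is $-p_1$.

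(1) Every circle with a twisted local system represents $j_*(a)$ for some $a\in R^\times$, and $\chi j_*(a)=a$.

(2) Over $\Z$, a twisted local system is a spin structure. Over $\F_2$, it is no additional structure. Now use $\Omega_2^{\mathit{Spin}}=\Z/2$ and $\Omega_3^{\mathit{Spin}}=\Omega_2^{SO}=\Omega_3^{SO}=0$. The values of $p_1$ on closed spin $4$-manifolds form $48\Z$, by Rokhlin's theorem. On closed oriented $4$-manifolds they form $3\Z$.

(3) By the above, forgetting the trivialization is surjective for $n=3$, and its kernel is a quotient of $\Z/48$. In characteristic $2$, the remaining bordism group is $\Omega_n^{SO}(B\F^\times)=H_n(\F^\times)$. In other characteristics, it is computed by a spectral sequence with
\[
E^2_{a,b}=H_a(\F^\times/\{\pm1\};\Omega_b^{\mathit{Spin}}),
\]
whose rows $b=1,2,3$ are $2$-torsion. This proves the first claim.

The homology of $Q(B\F^\times_+)$ is generated, up to translation, by finite coverings equipped with rank one local systems. The Legendrian that $j$ assigns to such a covering is the covering space itself. Taking its fundamental class is the homology suspension $H_n(Q(B\F^\times_+))\to H_n(B\F^\times)$. On spherical classes this is the stable Hurewicz map.

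(4) Since $\F^\times$ is divisible, $H_2(\F^\times/\{\pm1\})=\bigwedge^2\F^\times$. This group is generated by tori, so $h$ is onto. In characteristic $2$ we are done. Otherwise $E^2_{1,1}=0$, so the kernel is generated by $\eta\times\eta$, where $\eta$ is the non-bounding spin circle. Under (1), $\eta$ corresponds to $-1$. As $-1$ is a square, we can write $\eta=2\gamma$. Hence $\eta\times\eta=\gamma\times2\eta=0$.
\end{proof}

\begin{corollary}\label{cor:connected}
For a field $\F$, we have $\Omega_0(\F)=\Omega_1(\F)=0$.
\end{corollary}

\begin{proof}
The map $\chi$ is an isomorphism on $\pi_0$ and $\pi_1$. It is onto on $\pi_2$, because $K_2(\F)$ is generated by symbols, and these lie in the image of $\chi j_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
We use the following computations; see \cite[Chapters IV and VI]{We}. For $n=1,2,3,4$, the groups $K_n(\Z)$ are $\Z/2$, $\Z/2$, $\Z/48$, $0$. The stable stems $\pi_2^s=\Z/2$ and $\pi_3^s=\Z/24$ inject into $K_*(\Z)$. For $i\geq1$ we have $K_{2i}(\F_q)=0$ and $K_{2i-1}(\F_q)=\Z/(q^i-1)$. Finally, $\pi^s_3$ maps onto $K_3(\F_2)$.

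(1) The maps from the stable stems factor through $\chi$. By Proposition \ref{prop:classical} (2), the map $\chi:\Leg_3(\Z)\to K_3(\Z)$ is a homomorphism $\Z/48\to\Z/48$ that is injective on the subgroup of order $24$. This subgroup contains all elements of prime order, so $\chi$ is an isomorphism. Comparing orders shows that $\chi$ is also an isomorphism in the remaining cases with $n\leq3$. Since $K_4$ vanishes for both rings, (\ref{eq:les}) gives $\Omega_n=0$ for $n\leq3$.

(2) Here $K_{n+1}(\F_q)=0$, so $\Omega_n(\F_q)\to\Leg_n(\F_q)$ is injective.

(3) Localize at a prime $l\geq5$. By Proposition \ref{prop:classical} (3), $\Leg_2(\F_q)=0$ and $\Leg_3(\F_q)=\Z/(q-1)$. Thus $\Omega_2(\F_q)$ is the cokernel of $\chi:\Z/(q-1)\to\Z/(q^2-1)$. If $l\nmid q-1$, this cokernel is $\Z/(q+1)$. If $l\mid q-1$, then $\chi j_*$ is onto by the theorem of Harris and Segal \cite{HS}. In that case the cokernel and $\Z/(q+1)$ both vanish at $l$.
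\end{proof}

\section{Legendrian $2$-weaves and scissors congruence}\label{sec:weaves}

In this section $\F$ is algebraically closed. We identify the map $\partial$ in (\ref{eq:les}) by computing it on local systems of rank two, where it is given by weaves.

\subsection{The Bloch group}
Write $[x]\in\cP(\F)$ for the generator with cross ratio $x$, and let $B(\F)$ be the kernel of the Dehn invariant $[x]\mapsto x\wedge(1-x)$. We use the following results of Suslin and of Dupont and Sah; see \cite{Su}, \cite[Chapter 8]{Du}, and \cite[VI.5]{We}.
\begin{enumerate}
\item[(B1)] The group $\cP(\F)$ is uniquely divisible. The sequence
\[
0\to B(\F)\to\cP(\F)\to{\textstyle\bigwedge^2}\F^\times\to K_2(\F)\to0
\]
is exact, where the map to $K_2(\F)$ is the symbol.
\item[(B2)] The group $H_3(GL(\F))$ is generated by the homology of $GL_2(\F)$ and that of the diagonal matrices. There is a homomorphism $\beta:H_3(GL(\F))\to B(\F)$, the {\bf Bloch invariant}, that vanishes on the latter. On a simplicial cycle with a rank two local system, $\beta$ is computed by choosing a generic line at each vertex and summing the resulting classes of tetrahedra.
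\item[(B3)] The composite of $\beta$ with the Hurewicz map is a surjection $K_3(\F)\to B(\F)$. Its kernel is the image of $\pi_3Q(B\F^\times_+)$.
\end{enumerate}

\subsection{The obstruction cocycle}
By Corollary \ref{cor:connected}, the fiber $|\cW|$ of $\chi$ is simply connected. The primary obstruction to a section of $\chi$ therefore gives a homomorphism
\[
\theta:H_3(GL(\F))=H_3(BGL(\F)^+)\to\Omega_2(\F).
\]
Its composite with the Hurewicz map is $\partial$, up to sign. Let $V$ be a local system on a closed oriented $3$-manifold $B$. By (\ref{eq:square}), we can compute $\theta[B,V]$ as follows. Represent $V$ by a simple sheaf outside finitely many balls. Then add up the classes in $\pi_2|\cL_{V_b}|\cong\Omega_2(\F)$ of the restrictions to the boundaries of the balls, where $V_b$ denotes a stalk.

For a trivalent graph $G\subset S^2$, let $\widetilde\Lambda_G\subset J^1S^2$ be the two-sheeted Legendrian of \cite{TZ}. Its sheets cross above the edges of $G$, and near a vertex its front is $z=\pm\operatorname{Re}w^{3/2}$. A proper face coloring defines a simple sheaf $F\in\cL_{\F^2}(S^2)$. This sheaf is zero below the front, equals the given line between the sheets, and equals $\F^2$ above the front.

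\begin{lemma}\label{lem:satellite}
Under $\pi_2|\cL_{\F^2}|\cong\Omega_2(\F)$, the class of $F$ corresponds to the colored weave $\Lambda_G\subset\R^5$.
\end{lemma}

\begin{proof}
In Lemma \ref{lem:torsor}, take $E$ to be the restriction of $F$ to a pole of $S^2$ not on $G$. Then $c(F)$ is obtained by adding two parallel sheets above $\widetilde\Lambda_G$. To get a compactly supported object over $\R^2$, insert the null-cobordism of $c(E)$ around the pole. This closes the four sheets with two parallel cusp edges. The result is the satellite of $\widetilde\Lambda_G$ with the unknot, which is the definition of $\Lambda_G$; see \cite[Section 9.1]{RS}.
\end{proof}

\begin{proposition}\label{prop:cocycle}
Let $B$ be a compact oriented triangulated $3$-manifold with a rank two local system $V$. Choose a line at each vertex, so that the lines at the two ends of each edge are distinct under parallel transport. For an oriented tetrahedron $\sigma$, let $T(\sigma)$ be the class of the cone point torus colored by its four lines.
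\begin{enumerate}
\item If $B$ is closed, then $\theta[B,V]=\sum_\sigma T(\sigma)$.
\item If $B$ is a ball, then $\sum_\sigma T(\sigma)$ is the class of the colored weave dual to the triangulation of $\partial B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Remove a small ball around the center of each tetrahedron. In the remaining manifold, the dual $2$-skeleton is locally the product of $\R$ with an edge or a trivalent vertex. So there is a two-sheeted front that crosses itself above this skeleton and is locally the product of $\R$ with a weave.

Each complementary region contains one vertex of the triangulation. Define a sheaf to be zero below the front, the line of that vertex between the sheets, and $V$ above the front. It is locally pulled back from the sheaf of a colored weave, so it is simple. On the sphere inside $\sigma$ it restricts to the colored tetrahedral weave. On $\partial B$ it restricts to the colored dual weave. Both claims now follow from Lemma \ref{lem:satellite}.
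\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scissors}]
{\bf Step 1.} {\it The map $t$ is well defined, and (\ref{eq:polyhedron}) holds.} Colorings related by $GL_2(\F)$ give isomorphic sheaves. Apply Proposition \ref{prop:cocycle} (1) to the boundary of a $4$-simplex, with $V$ constant. This shows that $t$ respects (\ref{eq:five}). Applying (2) to the cone on the triangulation dual to $G$, with $\ell$ at the apex, gives (\ref{eq:polyhedron}).

\medskip
\noindent{\bf Step 2.} {\it We have $\theta=t\circ\beta$.} Every class in $H_3(GL_2(\F))$ is represented by a closed oriented $3$-manifold, so on this group the claim is Proposition \ref{prop:cocycle} (1). A sum of rank one local systems is represented by parallel sheets, so $\theta$ vanishes on the homology of the diagonal matrices. Now apply (B2). In particular, $\partial=\pm\,t\circ\beta$ on $K_3(\F)$.

\medskip
\noindent{\bf Step 3.} {\it The class of the brane is the Dehn invariant.} For the cone point torus with cross ratio $x$, the monodromies of the brane along a suitable basis of $H_1$ are $\pm x$ and $\pm(1-x)$; see \cite{TZ}. Under Proposition \ref{prop:classical} (4), the composite $\cP(\F)\to\Omega_2(\F)\to\Leg_2(\F)$ is therefore the Dehn invariant, up to an overall sign. By Proposition \ref{prop:classical} (3), the map $\chi:\bigwedge^2\F^\times\to K_2(\F)$ is the symbol, up to sign. [The group $\bigwedge^2\F^\times$ is a $\Q$-vector space, so the rational statement suffices.]

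\medskip
\noindent{\bf Step 4.} {\it The map $t$ is onto.} Let $\omega\in\Omega_2(\F)$. By (\ref{eq:les}), its brane lies in the kernel of the symbol. By (B1) and Step 3, we can subtract an element of the image of $t$ so that the brane bounds. The difference then lies in the image of $\partial$. By Step 2, this image is contained in the image of $t$.

\medskip
\noindent{\bf Step 5.} {\it The map $t$ is injective.} Suppose $t(\xi)=0$. By Step 3, $\xi\in B(\F)$, so (B3) gives $\kappa\in K_3(\F)$ with $\beta(\kappa)=\xi$. By Step 2, $\partial\kappa=0$, so $\kappa$ comes from $\Leg_3(\F)$. By Proposition \ref{prop:classical} (3), a non-zero multiple of $\kappa$ comes from $\pi_3Q(B\F^\times_+)$. Hence $\xi$ is torsion by (B3), and zero by (B1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3mfd}]
Since $|\cW|$ is simply connected and $B$ has dimension $3$, the only obstruction to the lift in Theorem \ref{thm:main} (2) is $\theta[B,V]=t(\beta[B,V])$. The first claim follows because $t$ is injective. For a hyperbolic holonomy, the Bloch--Wigner dilogarithm maps $\beta[B,V]$ to $\pm\mathit{vol}(B)\neq0$; see \cite{NY}.
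\end{proof}

\begin{example}
Consider the cone point torus over $\C$, with cross ratio $x$.

For $x=1/2$, the relation $[x]+[1-x]=0$ in $\cP(\C)$ shows that $[x]$ is torsion, and hence zero. This augmentation is therefore induced by a filling.

For $x=e^{\pi i/3}$, the Dehn invariant vanishes because $x$ is a root of unity. So the Legendrian bounds together with its Maslov potential and local system. Nevertheless it has no filling, since its volume is that of the regular ideal tetrahedron.
\end{example}

\end{document}
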